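\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry,lmodern}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Schw}{\mathcal{S}}
\newcommand{\Four}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
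\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\numberwithin{equation}{section}

\title{Toric periods beyond the spherical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split, absolutely simple adjoint group over a number field, not of type $\mathrm{A}_1$. We prove that every globally generic cuspidal representation of $G$ has nonzero periods over infinitely many anisotropic maximal tori, whose stable classes can be prescribed arbitrarily at finitely many places. For $\PGL(2)$ this statement is obstructed by a central $L$-value and by local signs. We also show that every Hecke--Maass cusp form on $\PGL(n,\Z)$, $n \geq 3$, has a nonzero integral over a whole packet of compact flats, for infinitely many totally real fields. The proof applies Poisson summation to the adjoint representation, together with the nonlinear symmetries coming from invariant polynomials.
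\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The works of Waldspurger, F.\ Sato and Suzuki--Wakatsuki}
Let $F$ be a number field with ring of ad\`eles $\A$, and let $\pi$ be a cuspidal automorphic representation of a semisimple $F$-group $G$. An anisotropic maximal torus $T \subset G$ defines the \emph{toric period}
\[ \Per_T(\phi) := \int_{T(F) \backslash T(\A)} \phi(t) \dd t, \qquad \phi \in \pi . \]
One would like to know for which tori this linear form is nonzero.

For $G = \PGL(2)$, the tori come from quadratic extensions $E|F$ and the space $T \backslash G$ is spherical. Waldspurger \cite{Wa85} proved that $\Per_T \neq 0$ if and only if every $\pi_v$ is $T(F_v)$-distinguished and
\[ L(\tfrac12, \pi)\, L(\tfrac12, \pi \otimes \chi_E) \neq 0 . \]
So all toric periods vanish when $L(\frac12,\pi)=0$. Otherwise infinitely many are nonzero \cite{Wa91, FH95}, but local obstructions remain: for instance, a discrete series of $\PGL(2,\R)$ has no vector fixed by the compact torus.

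Suzuki and Wakatsuki \cite{SW20, SW21} obtained such non-vanishing theorems from the zeta integrals with automorphic coefficients introduced by F.\ Sato \cite{Sa94}, applied to the prehomogeneous vector space of Bhargava's cubes. In their argument the open orbit produces the periods, while Poisson summation produces a singular term that cannot vanish. W.-W.\ Li \cite{Li20} developed a local theory covering this non-spherical example, with the arithmetic of the global integrals as its eventual aim.

For simple groups of any other type, $T \backslash G$ is not spherical and no analogue of Waldspurger's formula is known. We show that the comparison of regular and singular terms still gives a non-vanishing theorem, and that the $L$-value and the local obstructions both disappear from it.

\subsection{Toric periods in the non-spherical case}
We work under the following assumptions.

\begin{hypothesis}\label{hyp:main}
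The group $G$ is quasi-split, adjoint, absolutely simple and not of type $\mathrm{A}_1$. The representation $\pi$ is irreducible, cuspidal and globally generic.
\end{hypothesis}

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp:main}. Let $S$ be any finite set of places of $F$, and let $T_v$ be any maximal torus of $G$ over $F_v$, for $v \in S$. There are infinitely many pairwise non-isomorphic anisotropic maximal $F$-tori $T \subset G$ such that
\begin{itemize}
\item $T$ is stably conjugate to $T_v$ over $F_v$ for every $v \in S$;
\item $\Per_T$ is nonzero on $\pi$.
\end{itemize}
\end{theorem}

The set $S$ may contain Archimedean places and places where $\pi$ ramifies. For $\PGL(n)$, genericity is automatic and the theorem reads as follows. We write $\Per_E$ for the period over the torus $E^\times/F^\times$.

\begin{corollary}\label{cor:PGL}
Let $\pi$ be a cuspidal representation of $\PGL(n,\A)$ with $n \geq 3$, and let $E_v$ be an \'etale $F_v$-algebra of degree $n$ for each $v$ in a finite set $S$. There are infinitely many extensions $E|F$ of degree $n$, with Galois closure of group $\mathfrak{S}_n$, such that $E \otimes_F F_v \simeq E_v$ for $v \in S$ and $\Per_E \neq 0$ on $\pi$.
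\end{corollary}

Without local multiplicity one, the non-vanishing of $\Per_T$ says nothing about its value on a given vector. Our second result treats the vector of classical interest. View a Maass form $u$ for $\PGL(n,\Z)$ as a function of lattices in $\R^n$, invariant under homotheties and isometries. If $E$ is a totally real field of degree $n$ and $L \subset E \subset \R^n$ is a lattice with multiplier ring $\mathcal{O}$, put
\[ \Per_L(u) := \sum_{I \in \operatorname{Pic}(\mathcal{O})} \int_{(\R^\times)^n / \R^\times \mathcal{O}^\times} u(IL \cdot a) \dd a . \]
This is the integral of $u$ over a packet of compact flats in the sense of \cite{ELMV11}. For $n=2$ it is a trace of cycle integrals, and it vanishes identically when $L(\frac12,u)=0$.

\begin{theorem}\label{thm:Maass}
Let $u \neq 0$ be a Hecke--Maass cusp form for $\PGL(n,\Z)$, with $n \geq 3$. There are infinitely many totally real $\mathfrak{S}_n$-fields $E$ of degree $n$ containing a lattice $L$ with $\Per_L(u) \neq 0$. The algebras $E \otimes \Q_p$ can be prescribed for finitely many primes $p$.
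\end{theorem}

Theorem \ref{thm:spherical} gives the statement over number fields. These results are qualitative. They do not decide whether $\Per_T \neq 0$ for a torus given in advance, and the order $\mathcal{O}$ need not be maximal.

Automorphic forms with vanishing toric periods were considered by Zagier \cite{Za81}. For $\PGL(3)$, toric periods occur among the Fourier coefficients of the theta lift to $\mathrm{G}_2$ studied in \cite{GRS97}. In higher rank, Michels \cite{Mi22} and Harris \cite{Ha24} study flat periods when the flat is fixed and the form varies. Here the form is fixed.

\subsection{On the proofs}
We replace the prehomogeneous vector space by the Lie algebra $\g$, and consider
\[ \Theta(\Phi,\phi) = \int_{G(F) \backslash G(\A)} \phi(g) \sum_{X \in \g(F)} \Phi(g^{-1}Xg) \dd g . \]
For $\PGL(2)$ this is Shintani's lift \cite{Shi75}. The regular semisimple $X$ contribute toric periods. The argument then has three steps.

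\begin{description}
\item[The singular term] From the regular nilpotent $X$ we extract the Whittaker coefficients of $\phi$ for the generic characters that are trivial on the centralizer of $X$. Such characters exist exactly when $G$ is not of type $\mathrm{A}_1$.

\item[Symmetries] The form $\Theta$ is invariant under the Fourier transform and under multiplication by $\psi(P)$, for every invariant polynomial $P$ over $F$. On phase space these operators generate the shears
\[ (x,y) \mapsto (x, y+\nabla P(x)), \qquad (x,y) \mapsto (x + \nabla P(y), y). \]

\item[Transport] Over every local field, the shears carry a point detected by the singular term to a point lying over any given stable class of tori. A wave packet following this path turns the vanishing of periods into the vanishing of the singular term, which is a contradiction.
\end{description}

With quadratic $P$ alone, the symmetries are those of the Weil representation; compare their use in \cite{BP21}. For $\mathfrak{gl}(n)$, the same shears act on Calogero--Moser spaces in the work of Berest--Wilson \cite{BW00}. Our local test vectors are modelled on Howe vectors and on the localized vectors of Nelson--Venkatesh \cite{NV21}. The main geometric input is Proposition \ref{prop:transport}, whose proof is uniform in the type of $G$.

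\subsection*{Organization}
The global arguments are in \S\S\ref{sec:theta}--\ref{sec:nilpotent}. The shears are studied in \S\ref{sec:invariant}. Theorem \ref{thm:main} and Corollary \ref{cor:PGL} are proved in \S\ref{sec:packets}, and Theorem \ref{thm:Maass} in \S\ref{sec:spherical}.

\subsection*{Conventions}
Hypothesis \ref{hyp:main} is in force throughout. We fix a nontrivial character $\psi$ of $\A/F$ and use the same letter for its local components. We write $[H] = H(F) \backslash H(\A)$, with volume $1$ if $H$ is unipotent. Representations are identified with their spaces of smooth vectors, so the elements of $\pi$ are bounded and rapidly decreasing. Schwartz--Bruhat spaces are denoted by $\Schw$, and $\mathrm{Ad}(g^{-1})X$ is written $g^{-1}Xg$.

Let $r \geq 2$ be the absolute rank of $G$. Fix a nonzero invariant symmetric form $\ip{\cdot,\cdot}$ on $\g$ over $F$, and use it to define gradients. Let $B = AN$ be a Borel subgroup over $F$, with maximal torus $A$ and modulus character $\delta_B$. The height of roots gives a grading $\g = \bigoplus_j \g_j$, and there is a cocharacter $\rho$ of $A$ such that $\rho(\lambda)$ acts on $\g_j$ by $\lambda^j$. Let $\g_{\pm1}^\circ \subset \g_{\pm 1}$ be the open subsets where all root components are nonzero. Both are $A$-torsors. Fix $e \in \g_1^\circ(F)$ and $f \in \g_{-1}^\circ(F)$.

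We use the following results of Kostant \cite{Ko59, Ko63, Ko78}.
\begin{itemize}
\item The algebra $F[\g]^G$ is polynomial on homogeneous generators $P_1, \dots, P_r$. The zero fiber of $\chi := (P_1,\dots,P_r)$ is the nilpotent cone. For regular $X$, the $\nabla P_i(X)$ form a basis of the centralizer of $X$.
\item The element $e$ is regular, and $\fb$ is the only Borel subalgebra containing it. Its centralizer $Z$ lies in $N$, with Lie algebra $\fz \subset Fe + \g_{\geq 2}$. The orbit map identifies $Z \backslash N$ with $e + \g_{\geq 2}$.
\item For $\eta \in \g_{-1}^\circ$, the nilpotent elements of $\eta + \fb$ form a single free $N$-orbit. The same holds in Levi subalgebras.
\end{itemize}
Since $Z$ is unipotent, the regular nilpotent elements of $\g(k)$ form one $G(k)$-orbit for every field $k \supset F$.

\section{Theta integrals and their symmetries}\label{sec:theta}

For $\Phi \in \Schw(\g(\A))$ and $\phi \in \pi$, put
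\begin{equation}\label{eq:Theta}
\Theta(\Phi,\phi) := \int_{[G]} \phi(g) \sum_{X \in \g(F)} \Phi(g^{-1}Xg) \dd g .
\end{equation}
The sum of absolute values has moderate growth in $g$. Hence \eqref{eq:Theta} converges absolutely and is continuous in $\Phi$.

Let $v$ be a place and $P \in F_v[\g]^G$. Using the self-dual measure, define automorphisms of $\Schw(\g(F_v))$ by
\[ \Four\Phi(Y) := \int \Phi(X)\psi(-\ip{X,Y}) \dd X, \qquad m_P \Phi := \psi(P)\Phi, \qquad m'_P := \Four^{-1} m_{-P} \Four . \]
Let $\widetilde\Gamma_v$ be the group generated by all $m_P$ and $m'_P$. It contains a nonzero multiple of $\Four$, namely $m_{-q}m'_q m_{-q}$ with $q(X) = \frac12\ip{X,X}$, because $m'_q$ is convolution with a multiple of $\psi(q)$.

\begin{definition}
Let $S$ be a finite set of places. A family $(\Phi_v,\phi_v)_{v \in S}$, with $\Phi_v \in \Schw(\g(F_v))$ and $\phi_v \in \pi_v$, is \emph{null} if
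\[ \Theta\Bigl( \bigotimes_v \Phi_v, \bigotimes_v \phi_v \Bigr) = 0 \]
for all choices of the components outside $S$.
\end{definition}

\begin{lemma}\label{lem:symmetry}
If $(\Phi_v,\phi_v)_{v\in S}$ is null, so is $(\gamma_v\Phi_v,\phi_v)_{v \in S}$ for any $\gamma_v \in \widetilde\Gamma_v$.
\end{lemma}
\begin{proof}
Let $P \in F[\g]^G$. The ad\`elic operator $m_P$ preserves $\Theta$, since $\psi(P(X)) = 1$ for rational $X$. By Poisson summation, so does $m'_P$. Both act bijectively on the data outside $S$, so their components at $S$ preserve nullity.

For polynomials of bounded degree, $m_P\Phi_v$ and $m'_P\Phi_v$ depend continuously on $P$, and locally constantly if $v$ is finite. By weak approximation, nullity is therefore preserved when the polynomials at the places of $S$ are chosen independently.
\end{proof}

Suppose that some $\Phi_v$ is supported on regular semisimple elements with anisotropic centralizer. Unfolding \eqref{eq:Theta} gives
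\begin{equation}\label{eq:unfold}
\Theta(\Phi,\phi) = \sum_{X} \int_{T_X(\A) \backslash G(\A)} \Per_{T_X}(\pi(g)\phi)\, \Phi(g^{-1}Xg) \dd g .
\end{equation}
Here $X$ runs over the $G(F)$-classes of regular semisimple elements whose centralizer $T_X$ is anisotropic.

\section{The regular nilpotent term}\label{sec:nilpotent}

For $\eta \in \g_{-1}^\circ$, put $\psi_\eta(n) := \psi(\ip{\eta,\log n})$, and let $t_\eta \in A$ be defined by $t_\eta^{-1} f t_\eta = \eta$. Write $W_\phi$ for the $\psi_f$-Whittaker coefficient of $\phi$. For rational $\eta$ we have
\[ \int_{[N]} \phi(ng)\psi_\eta(n)^{-1} \dd n = W_\phi(t_\eta g). \]
By local uniqueness \cite{Sha74}, $W_\phi = \prod_v W_{\phi_v}$ for pure tensors. Each local factor is bounded, since the global Whittaker functions are bounded and $\pi$ is generic.

Set
\[ \Omega := \{ \eta \in \g_{-1}^\circ : \ip{\eta,e} = 0 \}. \]
As $r \geq 2$, this is a nonempty open subset of an $F$-vector space of dimension $r-1$. For $\eta \in \Omega$, the character $\psi_\eta$ is trivial on $Z$. Thus, for $\eta \in \Omega(F_v)$, we can define
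\[ D_\eta(\Phi_v,\phi_v) := \int_{Z(F_v) \backslash G(F_v)} W_{\phi_v}(t_\eta g)\, \Phi_v(g^{-1}eg) \dd g . \]

In Iwasawa coordinates $g = ntk$, write $t^{-1}n^{-1}ent = t^{-1}et + U$ with $U \in \g_{\geq 2}$. The invariant measure on $Z \backslash G$ becomes
\begin{equation}\label{eq:measure}
\dd g = \bigl| \det\bigl(\mathrm{Ad}(t^{-1}) \mid \g_1\bigr) \bigr| \dd t \dd U \dd k .
\end{equation}
Over a local field this is $\dd X \dd k$, with $\dd X$ a Haar measure on $\fn(F_v)$. It follows that $D_\eta$ converges absolutely, depends continuously on $\eta$, and satisfies
\begin{equation}\label{eq:D-bound}
|D_\eta(\Phi_v,\phi_v)| \leq \|W_{\phi_v}\|_\infty \int \int_{\fn(F_v)} |\Phi_v(k^{-1}Xk)| \dd X \dd k .
\end{equation}

\begin{proposition}\label{prop:nilpotent}
Suppose that for every $v \in S$ there is $\eta_v \in \Omega(F_v)$ with $D_{\eta_v}(\Phi_v,\phi_v) \neq 0$. Then $(\Phi_v,\phi_v)_{v \in S}$ is not null.
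\end{proposition}
\begin{proof}
By continuity and weak approximation, we may assume that all $\eta_v$ equal one $\eta \in \Omega(F)$.

We first choose the data outside $S$. At almost every place, the unramified data give $D_\eta = 1$. Indeed, $W_{\phi_v}(t) \neq 0$ requires $|\alpha(t)| \leq 1$ for all simple roots $\alpha$, and the integrality of $t^{-1}et$ requires the opposite inequalities. Then $t$ is a unit, and the integrality of $n^{-1}en$ forces $n$ to be integral modulo $Z$. At each remaining place outside $S$, take $\phi_v$ with $W_{\phi_v}(t_\eta) \neq 0$ and let $\Phi_v \geq 0$ be a small bump function at $e$. Again $D_\eta \neq 0$.

Fix a finite place $w \notin S$, and write $\A^w$ and $\Phi^w$ for the objects away from $w$. Assume that the family is null. We claim that
\begin{equation}\label{eq:I}
I(\phi') := \int_{Z(\A^w) \backslash G(\A^w)} \Bigl( \int_{[Z]} \phi'(zg) \dd z \Bigr) \Phi^w(g^{-1}eg) \dd g = 0
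\end{equation}
for every pure tensor $\phi'$ that agrees with $\phi = \bigotimes_v \phi_v$ away from $w$.

To see this, let $\Phi_w$ be the characteristic function of a small compact open neighborhood of $e$ consisting of regular elements. Multiply it by the characteristic function of $\{X : \|\chi(X)\| \leq \epsilon\}$ and let $\epsilon \to 0$. By dominated convergence, only the regular nilpotent $X$ survive in \eqref{eq:Theta}. Hence
\[ \int_{Z(F) \backslash G(\A)} \phi'(g)\, (\Phi^w \otimes \Phi_w)(g^{-1}eg) \dd g = 0 . \]
If the neighborhood is small enough, the $w$-component of $g$ lies in $Z(F_w)$ times a subgroup fixing $\phi'$. This gives \eqref{eq:I}.

Now exhaust $N(F_w)$ by compact open subgroups $N_1 \subset N_2 \subset \cdots$, and put
\[ \phi_j := \operatorname{vol}(N_j)^{-1} \int_{N_j} \psi_\eta(n)^{-1} \pi(n)\phi \dd n . \]
Fix $g \in G(\A^w)$, and let $u(n) := \phi(ng)\psi_\eta(n)^{-1}$, a continuous function on $[N]$. Its right average $u_j$ over $N_j$ satisfies $u_j(z) = \phi_j(zg)$ for $z \in Z(\A)$.

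The $u_j$ are $N_1$-invariant, and averaging commutes with right translation by $N(\A^w)$. So they form a bounded equicontinuous family. Every uniform limit point is $N(F_w)$-invariant, hence constant by strong approximation for $N$. Therefore $\phi_j(zg) \to W_\phi(t_\eta g)$ uniformly in $z$.

We may pass to the limit in $I(\phi_j)$. By reduction theory and rapid decay, $|\phi(ntk)| \ll \delta_B(t)^{-1}$ on all of $G(\A)$. Thus the inner integral in \eqref{eq:I} is $O(\delta_B(t)^{-1})$, uniformly in $j$. There are finite extensions $F_i|F$ such that $\g_1 = \bigoplus_i F_i$, and $t \mapsto t^{-1}et$ identifies $A$ with $\prod_i F_i^\times$. By \eqref{eq:measure}, our majorant is then bounded by Tate integrals over the $F_i$ with exponents at least $2$, which converge. We obtain
\[ 0 = \lim_j I(\phi_j) = W_{\phi_w}(t_\eta) \prod_{v \neq w} D_\eta(\Phi_v,\phi_v), \]
contrary to the choice of the data.
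\end{proof}

\section{Some invariant theory}\label{sec:invariant}

For a field $k \supset F$, let $\Gamma(k)$ be the group of automorphisms of $\g \times \g$ generated by
\[ u_P(x,y) := (x, y + \nabla P(x)), \qquad u'_P(x,y) := (x + \nabla P(y), y), \qquad P \in k[\g]^G . \]
These maps commute with $G$. They preserve the commutator $[y,x]$ and the standard symplectic form. The group contains the swap $u_{-q}u'_qu_{-q} : (x,y) \mapsto (y,-x)$. Let $\pr_1$ be the first projection, and put
\[ \cL(k) := \{ (e,y) : y \in \g(k),\ [y,e] = n^{-1}\eta n \text{ for some } n \in N(k),\ \eta \in \Omega(k) \}. \]
Since $[\g,e] = \fz^\perp$ contains $\g_{\geq -1} \cap e^\perp$, the set $\cL$ is parametrized by $N \times \Omega \times \fz$, an open subset of an affine space over $F$.

This section is devoted to the following result.

\begin{proposition}\label{prop:transport}
For every place $v$, the set $\chi(\pr_1(\Gamma(F_v)\cL(F_v)))$ contains a neighborhood of $0$ in $F_v^r$.
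\end{proposition}

We embed $F$ in $\CC$ and work with complex points unless otherwise stated. Let $\Sigma$ be the root system of $(\g,\fa)$.

Call $(x,y)$ \emph{normalized} if $x$ is a regular element of $\fa$. In that case we write
\[ y = y_0 + y', \quad y_0 \in \fa, \quad y' = \sum_{\alpha \in \Sigma} y_\alpha, \qquad \xi := [y,x] = \sum_{\alpha \in \Sigma} \xi_\alpha , \]
so that $\xi_\alpha = -\alpha(x)y_\alpha$. We set $\xi_\beta = 0$ when $\beta$ is not a root. Call a pair \emph{good} if it is conjugate to a normalized pair with all $\xi_\alpha \neq 0$. The good pairs form a Zariski-open set.

\subsection*{Infinitesimal moves}
For $t \in \fa$ regular, the equivariance of $\nabla P_i$ gives
\begin{equation}\label{eq:Hessian}
\nabla P_i(t + \epsilon y') = \nabla P_i(t) + \epsilon \sum_{\alpha} c_\alpha(i,t)\, y_\alpha + O(\epsilon^2), \qquad c_\alpha(i,t) := \frac{\alpha(\nabla P_i(t))}{\alpha(t)} .
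\end{equation}
As $i$ and $t$ vary, the vectors $(c_\alpha(i,t))_{\alpha>0}$ span $\CC^{\Sigma^+}$. Indeed, the $\nabla P_i(t)$ span $\fa$, so a linear relation would give $\sum_{\alpha>0} a_\alpha\, \alpha/\alpha(t) = 0$ in $\fa^*$ for all regular $t$. The terms have distinct poles, so all $a_\alpha$ vanish.

Let $(x,y)$ be normalized and $t \in \fa$. Consider the move
\begin{equation}\label{eq:move}
(x,y) \longmapsto (x + \epsilon b,\ t + y'), \qquad b := \nabla P_i(t+y').
\end{equation}
It is effected by an element of $\Gamma$ depending only on $x, y_0, t, i$ and $\epsilon$. For small $\epsilon$, we normalize the new pair by $\mathrm{Ad}\exp(\epsilon w_{i,t} + O(\epsilon^2))$, where
\[ w_{i,t} := \sum_\alpha b_\alpha/\alpha(x). \]
This changes $\xi$ into $\xi + \epsilon[w_{i,t},\xi] + O(\epsilon^2)$.

\begin{lemma}\label{lem:span}
Fix $x$, and view the $w_{i,t}$ as polynomial functions of $\xi$. Their linear span contains $\xi \mapsto \xi_\alpha + \xi_{-\alpha}$ for every root $\alpha$.
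\end{lemma}
\begin{proof}
The span is finite-dimensional, hence closed. By \eqref{eq:Hessian}, for regular $t$ it contains
\[ \lim_{s \to \infty} s^{2 - \deg P_i}\, w_{i,st} = -\sum_{\alpha>0} \frac{c_\alpha(i,t)}{\alpha(x)^2}\,(\xi_\alpha + \xi_{-\alpha}). \]
Now use the spanning property of the vectors $(c_\alpha(i,t))_{\alpha>0}$.
\end{proof}

\begin{lemma}\label{lem:roots}
Fix a root $\delta$. Let $c(\alpha,\beta)$ be an antisymmetric, vector-valued function on the pairs of roots with sum $\delta$, extended by zero to other pairs. If
\[ c(\alpha,\delta-\alpha) + c(-\alpha,\delta+\alpha) = 0 \qquad \text{for all } \alpha \in \Sigma, \]
then $c = 0$.
\end{lemma}
\begin{proof}
Let $\alpha + \beta = \delta$. If there is only one root length, regard all roots as long.

If $\alpha$ is long, then $\delta + \alpha$ is not a root, so $c(\alpha,\beta) = 0$. By antisymmetry the same holds if $\beta$ is long. If both are short, then $|\delta+\alpha|^2 = 2|\delta|^2 + |\alpha|^2$. So $\delta + \alpha$ is either a long root or not a root. In both cases $c(-\alpha,\delta+\alpha) = 0$, and hence $c(\alpha,\beta)=0$.
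\end{proof}

\subsection*{Existence of good pairs}

\begin{lemma}\label{lem:good}
The set $\Gamma(F)\cL(F)$ contains a good pair.
\end{lemma}
\begin{proof}
Let $\cY$ be the Zariski closure of $G\Gamma\cL$. Alternating words in the $u_P$ and $u'_P$, of bounded length and degree, are parametrized by affine spaces over $F$. Hence $\cY$ is irreducible, and $\Gamma(F)\cL(F)$ is Zariski-dense in $\Gamma\cL$. It suffices to find a good pair in $\cY$.

\emph{Step 1: $\cY$ contains a normalized pair.} Let $\mathcal{N}$ be the set of nilpotent elements of $\g_{\geq -1} \cap e^\perp$. It is defined by $r$ equations in a space of dimension $\dim\fn + 2r - 1$, so all its components have dimension at least $\dim\fn + r - 1$.

Every fiber of the projection $\mathcal{N} \to \g_{-1} \cap e^\perp$ has dimension $\dim\fn$. This follows from Kostant's theorem, applied to the Levi subalgebra determined by the support of the image point. The complement of $\Omega$ has dimension at most $r-2$. Consequently the part of $\mathcal{N}$ above $\Omega$, namely $\mathrm{Ad}(N)\Omega$, is dense in $\mathcal{N}$.

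Since $[\fa,e] \subset \fn \subset \mathcal{N}$, the closure of $\cL$ contains $\{e\} \times \fa$. Applying the swap gives a normalized pair in $\cY$.

\emph{Step 2: a closed set of roots.} Let $C$ be the variety of normalized pairs in $\cY$. By Step 1, it has an irreducible component $C_0$ with $GC_0$ dense in $\cY$. Let $R$ be the set of roots $\alpha$ such that $\xi_\alpha$ is not identically zero on $C_0$. We claim that $\alpha+\beta \in R$ whenever $\alpha,\beta \in R$ and $\alpha+\beta \in \Sigma$.

Translation of $y$ by the connected group $\fa$ preserves each component of $C$. So, starting from a point of $C_0$ on no other component, the move \eqref{eq:move} followed by normalization stays in $C_0$ for small $\epsilon$. If $\delta \in \Sigma \smallsetminus R$, it follows that $[w_{i,t},\xi]_\delta = 0$ on $C_0$. Lemma \ref{lem:span} gives
\[ [\xi_\alpha,\xi_{\delta-\alpha}] + [\xi_{-\alpha},\xi_{\delta+\alpha}] = 0 \qquad \text{for all } \alpha . \]
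By Lemma \ref{lem:roots}, $[\xi_\alpha,\xi_\beta]$ vanishes on $C_0$ whenever $\alpha + \beta = \delta$. As $C_0$ is irreducible, one of $\alpha,\beta$ lies outside $R$. This proves the claim.

\emph{Step 3: $R = \Sigma$.} By Step 2, $\mathfrak{h} := \fa + \sum_{\alpha \in R}\g_\alpha$ is a subalgebra, and $C_0 \subset \mathfrak{h} \times \mathfrak{h}$. Suppose $\mathfrak{h} \neq \g$.

If $R = -R$, then $\mathfrak{h}$ is a proper reductive subalgebra of maximal rank. By Borel--de Siebenthal, it is centralized by a nontrivial element of $A$, so it contains no regular nilpotent element of $\g$. But $[y,x]$ is regular nilpotent on a dense open subset of $\cY$, a contradiction.

If $R \neq -R$, then $\mathfrak{h}$ lies in a proper parabolic subalgebra $\mathfrak{p}$. The set $G(\mathfrak{p} \times \mathfrak{p})$ is closed, so it contains $\cL$. However, for $(e,y) \in \cL$, a parabolic subalgebra containing $e$ and $y$ contains $\fb$ and the element $[y,e] \in \g_{-1}^\circ + \fb$. It is therefore $\g$, again a contradiction.

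Thus $R = \Sigma$, and a general point of $C_0$ is good.
\end{proof}

\subsection*{Rigidity of good pairs}
Let $\mathcal{H}$ be the set of functions $P \circ \pr_1 \circ \gamma$ on $\g \times \g$, where $P \in \CC[\g]^G$ and $\gamma \in \Gamma$.

\begin{lemma}\label{lem:rigid}
Let $s \mapsto (x(s),y(s))$ be a holomorphic curve through a good pair at $s=0$. If every function in $\mathcal{H}$ is constant along it, then near $s=0$ it stays in one $G$-orbit.
\end{lemma}
\begin{proof}
Conjugating by a holomorphic family, we may assume that the curve is normalized. Since $\chi(x(s))$ is constant, so is $x(s)$. Since $\Gamma$ contains the swap, $P(t + y(s))$ is constant for all invariant $P$ and all $t \in \fa$. Taking $P = q$ shows that $y_0$ is constant. By homogeneity, $P_i(t + \epsilon y')$ is then constant as well. By \eqref{eq:Hessian}, its coefficient of $\epsilon^2$ is $\sum_{\alpha>0} c_\alpha(i,t)\ip{y_\alpha,y_{-\alpha}}$. We conclude that each
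\[ \tau_\alpha := \ip{\xi_\alpha,\xi_{-\alpha}} \]
is constant along the curve.

The move \eqref{eq:move} is effected by the same element of $\Gamma$ for all $s$, so the preceding paragraph applies to the moved curve. Differentiate its $\tau_\delta$ at $\epsilon = 0$ and use Lemma \ref{lem:span}. We find that
\begin{equation}\label{eq:triangles}
\ip{[\xi_\alpha + \xi_{-\alpha},\xi],\ \xi_\delta + \xi_{-\delta}} = \sigma(\alpha,\delta-\alpha) + \sigma(-\alpha,\delta+\alpha)
\end{equation}
is constant for all roots $\alpha,\delta$, where
\[ \theta(\alpha,\beta) := \ip{[\xi_\alpha,\xi_\beta],\xi_{-\alpha-\beta}}, \qquad \sigma(\alpha,\beta) := \theta(\alpha,\beta) + \theta(-\alpha,-\beta). \]
Lemma \ref{lem:roots}, applied to the derivative of \eqref{eq:triangles} in $s$, shows that $\sigma(\alpha,\beta)$ is constant whenever $\alpha,\beta,\alpha+\beta$ are roots.

The product $\theta(\alpha,\beta)\theta(-\alpha,-\beta)$ is a fixed multiple of $\tau_\alpha\tau_\beta\tau_{\alpha+\beta}$. Thus $\theta(\alpha,\beta)$ is a continuous root of a fixed quadratic polynomial, and is itself constant.

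Write $\xi_\alpha(s) = a_\alpha\,\xi_\alpha(0)$. We have shown that $a_\alpha a_{-\alpha} = 1$ and $a_{\alpha+\beta} = a_\alpha a_\beta$. Hence $a_\alpha = \alpha(a)$ for some $a \in A$, and $a$ conjugates $(x(0),y(0))$ to $(x(s),y(s))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transport}]
By Lemma \ref{lem:good}, choose $p = (e,y) \in \cL(F)$ and $\gamma_0 \in \Gamma(F)$ such that $\gamma_0 p$ is good. Each $H = P \circ \pr_1 \circ \gamma$ in $\mathcal{H}$ is a Hamiltonian for the one-parameter subgroup $h(s) := \gamma^{-1}u_{sP}\gamma$ of $\Gamma$, whose vector field is $(-\nabla_y H, \nabla_x H)$. We claim that the vectors
\begin{equation}\label{eq:velocities}
\frac{\dd}{\dd s}\Big|_{s=0} \chi(\pr_1(h(s)p))
\end{equation}
span $\CC^r$.

Otherwise there is a nonzero linear combination $Q$ of the $P_i$ such that $z := \nabla Q(e) \in \fz \smallsetminus \{0\}$ satisfies
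\[ \ip{z,\nabla_y H(p)} = 0 \qquad \text{for all } H \in \mathcal{H}. \]
Replacing $H$ by $H \circ u_{sQ}$, we see that every $H \in \mathcal{H}$ is constant on the line $s \mapsto (e,y+sz)$.

Apply Lemma \ref{lem:rigid} to the image of this line under $\gamma_0$. For small $s \neq 0$, some $g \in G$ then conjugates $(e,y)$ to $(e,y+sz)$. This $g$ centralizes $e$, so it lies in $N$. It also centralizes $[y,e]$, whose stabilizer in $N$ is trivial. Hence $g=1$ and $z = 0$, a contradiction.

By Zariski density, there are $r$ such subgroups $h_1,\dots,h_r$ defined over $F$ whose vectors \eqref{eq:velocities} are independent. The polynomial map
\[ (s_1,\dots,s_r) \longmapsto \chi\bigl(\pr_1(h_1(s_1)\cdots h_r(s_r)p)\bigr) \]
is defined over $F$, sends $0$ to $0$, and has invertible differential there. The inverse function theorem over $F_v$ completes the proof.
\end{proof}

\section{Wave packets and the proof of the main theorem}\label{sec:packets}

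\begin{proposition}\label{prop:local}
Let $v$ be any place and $T_v$ a maximal torus of $G$ over $k = F_v$. Let $U \subset \g(k)$ be the set of regular semisimple elements whose centralizer is stably conjugate to $T_v$. There exist $\Phi \in C_c^\infty(U)$, $\tilde\gamma \in \widetilde\Gamma_v$, $\phi \in \pi_v$ and $\eta \in \Omega(k)$ such that
\[ D_\eta(\tilde\gamma\Phi,\phi) \neq 0 . \]
\end{proposition}
\begin{proof}
The set $U$ is open, stable under $k^\times$, and a union of fibers of $\chi$. Its image under $\chi$ accumulates at $0$. By Proposition \ref{prop:transport}, there are $(e,y) \in \cL(k)$ and $\gamma \in \Gamma(k)$ with
\[ x_1 := \pr_1(\gamma(e,y)) \in U . \]
Write $\xi := [y,e] = n_0^{-1}\eta_0 n_0$, with $n_0 \in N(k)$ and $\eta_0 \in \Omega(k)$.

Let $\mu \in k^\times$ tend to infinity, through positive reals if $k$ is Archimedean, and put $\lambda = \mu^2$. In this proof $|\mu|$ denotes the ordinary modulus in the Archimedean case. Fix $\kappa \in C_c^\infty(\g(k))$ with $\kappa \geq 0$ and $\kappa(0) > 0$, and define the wave packet
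\[ \Psi_\lambda(X) := \kappa\bigl(\mu(X - \lambda e)\bigr)\, \psi(\lambda\ip{y,X}) . \]

\emph{Step 1: the nilpotent term detects $\Psi_\lambda$.} Choose $\phi_0 \in \pi_v$ with $W_{\phi_0}(1) = 1$. Put
\[ \eta := -\lambda^3\eta_0, \qquad \tau := t_\eta\,\rho(\lambda)^{-1} = t_{-\lambda^2\eta_0}, \qquad \phi_\lambda := \pi_v(n_0^{-1}\tau^{-1})\phi_0 . \]
After the substitution $g \mapsto \rho(\lambda)^{-1}g$, the number $D_\eta(\Psi_\lambda,\phi_\lambda)$ equals, up to a phase and a fixed power of $|\mu|$,
\begin{equation}\label{eq:packet}
\int_{Z(k) \backslash G(k)} W_{\phi_0}(\tau n_0 g n_0^{-1}\tau^{-1})\, \psi(\lambda^2\ip{y,g^{-1}eg})\, \kappa\bigl(\mu^3(g^{-1}eg - e)\bigr) \dd g .
\end{equation}

The orbit map embeds $Z \backslash G$ as a locally closed subvariety of $\g$. So, on the support of the integrand, we may take $g = \exp V$ with $V = O(|\mu|^{-3})$. Then
\[ \lambda^2\ip{y,g^{-1}eg} = \lambda^2\ip{y,e} + \lambda^2\ip{\xi,V} + O(|\mu|^{-2}). \]

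Factor $n_0 g n_0^{-1} = n\bar b$, with $n \in N(k)$ and $\bar b$ in the opposite Borel subgroup. Both factors are within $O(|\mu|^{-3})$ of $1$. As $\eta_0$ is orthogonal to $\g_{\leq 0}$, we have
\[ \ip{\eta_0,\log n} = \ip{\xi,V} + O(|\mu|^{-6}). \]
Conjugation by $\tau$ contracts the opposite unipotent radical, so $\tau\bar b\tau^{-1} \to 1$ uniformly. Therefore
\[ W_{\phi_0}(\tau n_0 g n_0^{-1}\tau^{-1}) = \psi(-\lambda^2\ip{\eta_0,\log n})\, W_{\phi_0}(\tau\bar b\tau^{-1}) = \psi(-\lambda^2\ip{\xi,V})\,(1 + o(1)). \]
The two oscillating factors in \eqref{eq:packet} cancel. Since $\kappa \geq 0$, there is a constant $C$ such that, for large $\mu$,
\begin{equation}\label{eq:lower}
|D_\eta(\Psi_\lambda,\phi_\lambda)| \geq |\mu|^{-C} .
\end{equation}

\emph{Step 2: moving the packet.} We say that a family $(\Phi_\lambda)$ is \emph{concentrated at} $(a,b) \in \g(k)^2$ in the following situations.
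\begin{itemize}
\item For non-Archimedean $k$: the supports of $\Phi_\lambda$ and $\Four\Phi_\lambda$ lie within $O(|\mu|)$ of $\lambda a$ and $\lambda b$, respectively.
\item For Archimedean $k$: let $\mathsf{X}$ be multiplication by the variable, and $\mathsf{Y} := \Four^{-1}\mathsf{X}\Four$. We require
\[ \|M\Phi_\lambda\|_2 \ll_M |\mu|^{-d} \]
for every product $M$ of $d \geq 0$ real coordinates of $\mathsf{X}/\lambda - a$ and $\mathsf{Y}/\lambda - b$.
\end{itemize}
In both cases $(\Psi_\lambda)$ is concentrated at $(e,y)$.

For $P \in k[\g]^G$, put $P_\lambda(X) := \lambda^2P(X/\lambda)$. We claim that $m_{P_\lambda}$ changes concentration at $(a,b)$ into concentration at $u_P(a,b)$.

In the non-Archimedean case, the condition on $\Four\Phi_\lambda$ says that $\psi(-\lambda\ip{b,X})\Phi_\lambda(X)$ is invariant under translations of size $c/|\mu|$, for some $c > 0$. The claim follows because, on the support of $\Phi_\lambda$,
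\[ P_\lambda(X+V) - P_\lambda(X) = \lambda\ip{\nabla P(a),V} + O(|\mu|\,\|V\|) \qquad (\|V\| \leq 1). \]
In the Archimedean case, $m_{P_\lambda}$ is unitary and
\[ m_{P_\lambda}^{-1}\bigl(\mathsf{Y}/\lambda - b - \nabla P(a)\bigr)m_{P_\lambda} = (\mathsf{Y}/\lambda - b) + \bigl(\nabla P(\mathsf{X}/\lambda) - \nabla P(a)\bigr). \]
The last term is a polynomial in $\mathsf{X}/\lambda - a$ without constant term, which proves the claim.

By Fourier transform, $m'_{P_\lambda}$ corresponds to $u'_P$ in the same way. Write $\gamma$ as a word in the $u_P$ and $u'_P$, and let $\gamma_\lambda \in \widetilde\Gamma_v$ be the same word in the $m_{P_\lambda}$ and $m'_{P_\lambda}$. Then $(\gamma_\lambda\Psi_\lambda)$ is concentrated at $\gamma(e,y)$.

\emph{Step 3: truncation.} Choose $\omega \in C_c^\infty(U)$ equal to $1$ near $x_1$, and put
\[ \Phi_\lambda(X) := \omega(X/\lambda)\,(\gamma_\lambda\Psi_\lambda)(X), \qquad R_\lambda := \gamma_\lambda\Psi_\lambda - \Phi_\lambda . \]
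Then $\Phi_\lambda \in C_c^\infty(U)$. In the non-Archimedean case, $R_\lambda = 0$ for large $\mu$.

In the Archimedean case, $1 - \omega$ and all its derivatives are $O(\|X - x_1\|^{2j})$ for every $j$. By the Leibniz rule, $\|MR_\lambda\|_2 = O(|\mu|^{-j})$ for every $j$ and every monomial $M$ in $\mathsf{X}/\lambda$ and $\mathsf{Y}/\lambda$. The conjugation formulas show that $\gamma_\lambda^{-1}$ preserves this property. Hence every Schwartz seminorm of $\gamma_\lambda^{-1}R_\lambda$ decays faster than any power of $|\mu|$.

Since $\phi_\lambda$ is a translate of $\phi_0$, the norm $\|W_{\phi_\lambda}\|_\infty$ does not depend on $\lambda$. Now \eqref{eq:D-bound} and \eqref{eq:lower} give $D_\eta(\gamma_\lambda^{-1}\Phi_\lambda,\phi_\lambda) \neq 0$ for large $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given finitely many maximal $F$-tori, choose a finite place $w \notin S$ at which they and $G$ are all split. Add $w$ to $S$, with an anisotropic maximal torus $T_w$, for example an unramified torus of Coxeter type. Any torus satisfying the enlarged local conditions is anisotropic and is isomorphic to none of the given ones. So it suffices to find one such torus with $\Per_T \neq 0$.

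Suppose there is none. For $v \in S$, take $\Phi_v, \tilde\gamma_v, \phi_v$ from Proposition \ref{prop:local}. Every term of \eqref{eq:unfold} vanishes, so $(\Phi_v,\phi_v)_{v \in S}$ is null. By Lemma \ref{lem:symmetry}, $(\tilde\gamma_v\Phi_v,\phi_v)_{v \in S}$ is null as well. This contradicts Proposition \ref{prop:nilpotent}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PGL}]
Cuspidal representations of $\PGL(n)$ are generic \cite{Sha74}, and stable classes of maximal tori correspond to isomorphism classes of \'etale algebras of degree $n$. Enlarge $S$ by finite places carrying unramified algebras of every cycle type. A subgroup of $\mathfrak{S}_n$ that meets every conjugacy class is the whole group, so Theorem \ref{thm:main} gives the result.
\end{proof}

\section{Spherical vectors at real places}\label{sec:spherical}

Let $G = \PGL(n)$ with $n \geq 3$. We take $\ip{X,Y} = \tr(XY)$ on $\g = \mathfrak{sl}(n)$, the diagonal torus $A$, and
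\[ e = \sum_i E_{i,i+1}, \qquad f = \sum_i E_{i+1,i}. \]

\begin{theorem}\label{thm:spherical}
In Corollary \ref{cor:PGL}, let $S_0$ be a set of real places, disjoint from $S$, at which $\pi_v$ has a nonzero vector $\phi_v^\circ$ fixed by $K := \mathrm{PO}(n)$. Then the fields $E$ can be chosen to split completely at $S_0$ and to satisfy
\[ \Per_E\Bigl( \bigotimes_{v \in S_0} \pi_v(g_v)\phi_v^\circ \otimes \phi' \Bigr) \neq 0 \quad \text{for some } \phi' \in \bigotimes_{v \notin S_0}\pi_v . \]
Here $g_v \in G(F_v)$ is any element such that $g_v A g_v^{-1}$ is the torus of $E$ over $F_v$.
\end{theorem}

We need a substitute for Proposition \ref{prop:local} that keeps the vector fixed. Fix $v \in S_0$, drop it from the notation, and identify groups with their real points. Put $W := W_{\phi^\circ}$.

Let $\fs \subset \g$ be the space of symmetric matrices, and $\fs^{\mathrm{rs}}$ the subset with distinct eigenvalues. Choose $\beta \in C_c^\infty(K \backslash G / K)$ such that $\int_G \beta(g)\pi(g^{-1})\phi^\circ \dd g = \phi^\circ$. For $K$-invariant $h \in C_c^\infty(\fs^{\mathrm{rs}})$, let $\Phi_h$ be the density of the push-forward of $\beta(g)h(Y)\dd g \dd Y$ under the submersion
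\[ G \times \fs^{\mathrm{rs}} \to \g, \qquad (g,Y) \mapsto gYg^{-1}. \]
It is smooth and compactly supported, on matrices with distinct real eigenvalues.

For diagonal regular $Y$, the Weyl integration formulas on $\fs$ and $\g$ show that $\Phi_h(g^{-1}Yg) = c_h(Y)\int_A \beta(g^{-1}a)\dd a$ for a scalar $c_h(Y)$. Hence every continuous $A$-invariant linear form $\ell$ on $\pi$ satisfies
\begin{equation}\label{eq:reproduce}
\int_{A \backslash G} \Phi_h(g^{-1}Yg)\,\ell(\pi(g)\phi^\circ) \dd g = c_h(Y)\,\ell(\phi^\circ).
\end{equation}

\begin{proposition}\label{prop:spherical}
There exist $h$ as above and $\eta \in \Omega(\R)$ with $D_\eta(\Four\Phi_h,\phi^\circ) \neq 0$.
\end{proposition}

We use the Givental-type formula for the class one Whittaker function \cite{GKLO06, IS07}. Let $\nu_1,\dots,\nu_n$ be the Langlands parameters of $\pi$. For a positive diagonal matrix $y$, the formula reads
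\begin{equation}\label{eq:Givental}
W(y) = C\,\delta_B(y)^{1/2} \int \exp\Bigl( -c\sum_{1 \leq j \leq k < n} \Bigl[ \frac{x_{k+1,j}^2}{x_{k,j}^2} + \frac{x_{k,j}^2}{x_{k+1,j+1}^2} \Bigr] \Bigr) \prod_{k=1}^n \Bigl(\frac{p_k}{p_{k-1}}\Bigr)^{\nu_k} \dd^\times x .
\end{equation}
Here $C \neq 0$ and $c > 0$ are constants, $x_{n,j} = y_j$, $p_k = \prod_j x_{k,j}$ and $p_0 = 1$. The integral is over $x_{k,j} > 0$ for $1 \leq j \leq k < n$.

Write $W(t_1,\dots,t_{n-1})$ for the value at the diagonal matrix with $y_i/y_{i+1} = t_i$. It depends only on the $|t_i|$. We have the standard estimate
\begin{equation}\label{eq:W-bound}
|W(t)| \ll \prod_i \min(1,|t_i|)^{\kappa_i} \quad \text{for any } \kappa_i < \frac{i(n-i)}{2} - \min(i,n-i)\max_j|\operatorname{Re}\nu_j| .
\end{equation}
It can be read off from \eqref{eq:Givental}: in logarithmic coordinates, the exponential factor decays doubly exponentially outside the Gelfand--Tsetlin polytope, and on that polytope the vector $(\log p_k/p_{k-1})_k$ lies in the convex hull of the permutations of $\log y$.

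Since $|\operatorname{Re}\nu_j| < \frac12$ by \cite{LRS99}, we can take all $\kappa_i > 1$ when $n \geq 4$, and all $\kappa_i > \frac12$ when $n = 3$.

\begin{proof}[Proof of Proposition \ref{prop:spherical}]
\emph{Step 1: a formula for the nilpotent term.} Let $\eta = \sum_i a_iE_{i+1,i} \in \Omega(\R)$, and put $b_i := a_1 + \dots + a_i$, so that $b_{n-1} = 0$. For $X \in \g$, put
\[ \hat h(X) := \int_{\fs} h(Y)\psi(-\tr XY) \dd Y . \]
Then $\Four\Phi_h(X) = \int_G \beta(g)\hat h(g^{-1}Xg)\dd g$. The function $\hat h$ decays rapidly on the nilpotent cone, because $\|X + {}^tX\|^2 = 2\|X\|^2$ there. Fubini's theorem, the choice of $\beta$ and \eqref{eq:measure} give
\[ D_\eta(\Four\Phi_h,\phi^\circ) = \int_{\fn} W(t_\eta g_X)\,\hat h(X) \dd X, \]
where $g_X \in B$ satisfies $g_X^{-1}eg_X = X$.

Write $X_i := X_{i,i+1}$ and $g_X = n't$ with $n' \in N$ and $t \in A$. The simple roots take the values $1/X_i$ on $t$, and
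\[ X_{i,i+2} = (n'_{i+1,i+2} - n'_{i,i+1})X_iX_{i+1}. \]
Summation by parts yields
\[ W(t_\eta g_X) = W\Bigl(\frac{a_1}{X_1},\dots,\frac{a_{n-1}}{X_{n-1}}\Bigr)\, \psi\Bigl( -\sum_{i=1}^{n-2} \frac{b_iX_{i,i+2}}{X_iX_{i+1}} \Bigr). \]

Let $Y(d,u,s) \in \fs$ be the matrix with diagonal $d$, first off-diagonal $u$, second off-diagonal $s$, and zeros elsewhere. Fourier inversion in the $X_{ij}$ with $j \geq i+2$ shows that $D_\eta(\Four\Phi_h,\phi^\circ)$ is a positive constant times
\begin{equation}\label{eq:J}
J_a(h) := \int_{\R^{n-1}} W\Bigl(\frac{a_1}{X_1},\dots,\frac{a_{n-1}}{X_{n-1}}\Bigr)\, H_h\Bigl(X; \Bigl(\frac{-b_i}{X_iX_{i+1}}\Bigr)_i\Bigr) \dd X,
\end{equation}
where
\[ H_h(X;s) := \iint h(Y(d,u,s))\,\psi\Bigl(-\sum_i X_iu_i\Bigr) \dd d \dd u . \]
The expression \eqref{eq:J} makes sense for every $h \in \Schw(\fs)$.

\emph{Step 2: the Gaussian.} Let $h_0(Y) := \exp(-\tr Y^2)$. Up to a positive constant,
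\[ J_a(h_0) = \int_{\R_{>0}^{n-1}} W\Bigl(\frac{|a_1|}{X_1},\dots,\frac{|a_{n-1}|}{X_{n-1}}\Bigr) \exp\Bigl( -c'\sum_i X_i^2 - 2\sum_i \frac{b_i^2}{X_i^2X_{i+1}^2} \Bigr) \dd X, \]
with $c' > 0$. Insert \eqref{eq:Givental}. Replace $a$ by $R^{3/2}a$, and rescale
\[ X_i \mapsto R^{1/2}X_i, \qquad x_{k,j} \mapsto R^{(k+1)/2 - j}x_{k,j}. \]
Every term in the exponent is multiplied by $R$. Use the logarithms $\zeta$ of the integration variables as coordinates, with $y_n = 1$. We get
\[ J_{R^{3/2}a}(h_0) = C'R^{\sigma} \int \exp\bigl(-R\,\mathcal{G}(\zeta) + \ell(\zeta)\bigr) \dd\zeta . \]
Here $C' \neq 0$, $\sigma \in \CC$, the form $\ell$ is complex linear, and $\mathcal{G}$ is a positive combination of exponentials of real linear forms.

There is no nonzero direction in which all these linear forms are $\leq 0$. In such a direction, no $X_j$ increases, and neither does
\[ \frac{|a_j|}{X_j} = \frac{x_{n,j}}{x_{n-1,j}} \cdot \frac{x_{n-1,j}}{x_{n,j+1}} . \]
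So the $X_j$ and both ratios are constant, which fixes row $n-1$ of the array $(x_{k,j})$. The same argument fixes the lower rows in turn.

Thus $\mathcal{G}$ is proper and strictly convex, with a unique non-degenerate minimum $\zeta_0$. By Laplace's method, the integral is asymptotic to a nonzero constant times a power of $R$ times $\exp(-R\,\mathcal{G}(\zeta_0))$. We may therefore fix $a$ with $J_a(h_0) \neq 0$.

\emph{Step 3: removing the singular matrices.} Let $\omega \in C_c^\infty(\R)$ be even, with values in $[0,1]$ and equal to $1$ near $0$. Denoting the eigenvalues of $Y$ by $\lambda_i$, put
\[ h_\epsilon(Y) := h_0(Y)\,\omega(\epsilon\|Y\|) \prod_{i<j} \Bigl( 1 - \omega\Bigl(\frac{\lambda_i - \lambda_j}{\epsilon}\Bigr) \Bigr). \]
This is a $K$-invariant element of $C_c^\infty(\fs^{\mathrm{rs}})$. With $r_\epsilon := h_0 - h_\epsilon$, it remains to show that $J_a(r_\epsilon) \to 0$ as $\epsilon \to 0$.

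Suppose $n \geq 4$. By \eqref{eq:W-bound}, the Whittaker factor in \eqref{eq:J} is integrable. For fixed $u$ and $s$, the matrix $Y(d,u,s)$ has distinct eigenvalues for almost all $d$. Hence $H_{r_\epsilon} \to 0$ pointwise and boundedly, and dominated convergence applies.

Suppose $n = 3$. The Whittaker factor is now square-integrable, and $s$ is a single variable. From $\sup_s|H|^2 \leq 2\int|H|\,|\partial_sH|\dd s$, Plancherel's formula in $u$ and the Cauchy--Schwarz inequality, we get
\[ \int_{\R^2} \sup_s |H_{r_\epsilon}(X;s)|^2 \dd X \ll \bigl\|(1+\|Y\|)^2r_\epsilon\bigr\|_2\, \bigl\|(1+\|Y\|)^2\nabla r_\epsilon\bigr\|_2 . \]
The first factor tends to $0$. The second stays bounded. Indeed, the cutoff has gradient $O(1/\epsilon)$ where two eigenvalues are within $O(\epsilon)$, and $O(1)$ elsewhere. The former set has weighted Gaussian measure $O(\epsilon^2)$, because the density of the eigenvalues is $\prod_{i<j}|\lambda_i - \lambda_j|$. One more application of Cauchy--Schwarz gives $J_a(r_\epsilon) \to 0$.
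\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spherical}]
Enlarge $S$ as in \S\ref{sec:packets}. It suffices to find one field with the required properties, so suppose there is none. Take the data of Proposition \ref{prop:local} at $S$, and the data $(\Phi_h,\phi_v^\circ)$ of Proposition \ref{prop:spherical} at $S_0$. By \eqref{eq:unfold} and \eqref{eq:reproduce}, this family is null. By Lemma \ref{lem:symmetry}, it stays null after we apply the $\tilde\gamma_v$ at $S$ and $\Four$ at $S_0$. This contradicts Proposition \ref{prop:nilpotent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Maass}]
Apply Theorem \ref{thm:spherical} to the representation generated by $u$, with $F = \Q$ and $S_0 = \{\infty\}$. The finite part of $\pi$ is spanned by the translates of its spherical vector, so we may take $\phi'$ to be a single translate. This translate determines a lattice $L \subset E$, and the corresponding ad\`elic period is a positive multiple of $\Per_L(u)$.
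\end{proof}

\begin{thebibliography}{99}

\bibitem{BW00} Yu.~Berest and G.~Wilson, \emph{Automorphisms and ideals of the Weyl algebra}, Math. Ann. \textbf{318} (2000).

\bibitem{BP21} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021).

\bibitem{ELMV11} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. \textbf{173} (2011).

\bibitem{FH95} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995).

\bibitem{GKLO06} A.~Gerasimov, S.~Kharchev, D.~Lebedev and S.~Oblezin, \emph{On a Gauss--Givental representation of quantum Toda chain wave function}, Int. Math. Res. Not. (2006).

\bibitem{GRS97} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{A tower of theta correspondences for $G_2$}, Duke Math. J. \textbf{88} (1997).

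\bibitem{Ha24} P.~Harris, \emph{Uniform bounds for maximal flat periods on $\mathrm{SL}_n(\R)$}, arXiv:2410.15450.

\bibitem{IS07} T.~Ishii and E.~Stade, \emph{New formulas for Whittaker functions on $\GL(n,\R)$}, J. Funct. Anal. \textbf{244} (2007).

\bibitem{Ko59} B.~Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. \textbf{81} (1959).

\bibitem{Ko63} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963).

\bibitem{Ko78} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978).

\bibitem{Li20} W.-W.~Li, \emph{Variations on themes of Sato}, arXiv preprint (2020).

\bibitem{LRS99} W.~Luo, Z.~Rudnick and P.~Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. \textbf{66}, Part 2 (1999).

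\bibitem{Mi22} B.~Michels, \emph{The maximal growth of toric periods and oscillatory integrals for maximal flat submanifolds}, arXiv:2206.07409.

\bibitem{NV21} P.~D.~Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem{Sa94} F.~Sato, \emph{Zeta functions of prehomogeneous vector spaces with coefficients related to periods of automorphic forms}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994).

\bibitem{Sha74} J.~A.~Shalika, \emph{The multiplicity one theorem for $\GL_n$}, Ann. of Math. \textbf{100} (1974).

\bibitem{Shi75} T.~Shintani, \emph{On construction of holomorphic cusp forms of half integral weight}, Nagoya Math. J. \textbf{58} (1975).

\bibitem{SW20} M.~Suzuki and S.~Wakatsuki, \emph{Zeta functions and nonvanishing theorems for toric periods on $\GL_2$}, arXiv:2005.02017.

\bibitem{SW21} M.~Suzuki and S.~Wakatsuki, \emph{Explicit mean value theorems for toric periods and automorphic $L$-functions}, arXiv:2103.04589.

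\bibitem{Wa85} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985).

\bibitem{Wa91} J.-L.~Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. \textbf{3} (1991).

\bibitem{Za81} D.~Zagier, \emph{Eisenstein series and the Riemann zeta function}, in Automorphic Forms, Representation Theory and Arithmetic (Bombay, 1979), Tata Inst. Fund. Res., 1981.

\end{thebibliography}

\end{document}
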